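\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}{\mathsf{a}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}

\title{Mean-Field Avalanches for Driven Elastic Interfaces\\ in High Dimensions}
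\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the size distribution of the stationary avalanches of an elastic interface over $\Z^d$ that is pulled through independent Poisson obstacles by a spring of stiffness $m^2$. The elastic kernel is fixed, sufficiently spread out, and decays like $|x|^{-d-\alpha}$, where $\alpha<4$ and $d/\alpha$ is large. This includes kernels of finite variance, whose large-scale elasticity is Laplacian. As $m\to0$, the avalanche measure has tail $(\pi\chi s)^{-1/2}$ throughout the range $1\ll s\ll m^{-4}$, for a constant $\chi>0$. On the scale $m^{-4}$ it converges to the inverse Gaussian L\'evy measure of the Alessandro--Beatrice--Bertotti--Montorsi model. The variance of the height stays bounded. This proves, for these interfaces, the predictions $\tau=3/2$ and $\zeta=0$ for depinning above the upper critical dimension, together with the predicted cutoff function. The proof adds the elastic couplings one length scale at a time and shows that the avalanches of one scale act as the individuals of a nearly critical branching process at the next.
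\end{abstract}

\section{Introduction}

Let $(\Pi_x)_{x\in\Z^d}$ be independent Poisson processes on $\R^2$ with intensity $\mathrm dh\,\mu(\mathrm d\theta)$. A point $(h,\theta)\in\Pi_x$ is an \textit{obstacle} of strength $\theta$ at height $h$ above the site $x$. An \textit{interface} is a function $u:\Z^d\to\R$, and its \textit{stress} at $x$ is
\begin{equation}\label{eq:stress}
 \sigma_x=(1-m^2)\sum_y\cJ(x-y)(u_y-u_x)-m^2u_x+f_x .
\end{equation}
Here the probability kernel $\cJ$ describes elasticity, $m^2$ is the stiffness of a confining spring, and $f$ is the external \textit{load}. A site rests on an obstacle as long as the strength of that obstacle exceeds its stress. Otherwise it advances to the next obstacle that can hold it. With $J:=(1-m^2)\cJ$, equilibria therefore solve
\begin{equation}\label{eq:equilibrium}
 u_x=T_x\big(f_x+(Ju)_x\big),
 \qquad
 T_x(r):=\inf\{h:(h,\theta)\in\Pi_x,\ h+\theta>r\}.
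\end{equation}
By the no-passing rule of \cite{Middleton}, slow forward driving selects the least solution. As the load grows, this solution advances by jumps called \textit{avalanches}. We write $\nu_m$ for the intensity of avalanche sizes per unit of load. The limit $m\to0$ is the depinning transition, a standard model for magnetic domain walls, crack fronts and faults; see the survey \cite{Fisher}.

Renormalization group computations \cite{NSTL,NarayanFisher} predict that the upper critical dimension of this transition is $4$ for short-range elasticity. For $\cJ(x)\asymp|x|^{-d-\alpha}$ the predicted value is $2(\alpha\wedge2)$. Above it the interface should be flat, and large avalanches should obey
\begin{equation}\label{eq:ABBM}
 \nu_m(\mathrm ds)\approx\frac1{\sqrt{4\pi\chi}}\,s^{-3/2}
 \exp\Big(-\frac{m^4s}{4\chi}\Big)\dd s
\end{equation}
for some $\chi>0$. This is the law of the ABBM model \cite{ABBM}, which replaces the interface by one particle in a Brownian force landscape. It was derived for fully connected interfaces in \cite{Fisher,ZCDS}. Le Doussal and Wiese \cite{LeDoussalWiese} obtained it in finite dimensions from field theory, which is not a rigorous derivation.

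The law \eqref{eq:ABBM} is exact in the Brownian force model, where the pinning force has independent increments in the height and avalanches form a branching process \cite{LeDoussalWiese,TLW,LeDoussal}. The same measure describes the large families of nearly critical Hawkes processes \cite{WXZ}. Periodic media are related to the Abelian sandpile \cite{NarayanMiddleton}, whose high-dimensional exponents were proved in \cite{HutchcroftSandpile} through uniform spanning forests. Neither exact structure is available for obstacles that are independent in the height direction. For such media the mathematical literature establishes pinned and moving phases and criteria for them \cite{DDS,DondlScheutzow,BodineauTeixeira}. We know of no earlier proof of an avalanche exponent for such a medium in finite dimension.

We prove \eqref{eq:ABBM}, at the level of tails, when $\alpha<4$, $d/\alpha$ is large, and $\cJ$ is spread out. As in high-dimensional percolation \cite{HaraSlade}, the kernel is fixed before the critical limit is taken. We do not reach the predicted threshold $d>2(\alpha\wedge2)$, and we do not treat nearest-neighbor elasticity.

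The form of the answer has a short explanation. Let $J_k$ retain the couplings of length at most $\rho_k$, and let $\eps_k$ be the fraction of load that it dissipates. Let $\psi_k$ be the Laplace exponent of its avalanche measure. Passing to $J_{k+1}$ feeds a fraction $\eps_k-\eps_{k+1}$ of each avalanche back into the system as a thinly spread load. If this load triggered independent avalanches, we would have the busy-period equation
\begin{equation}\label{eq:busy}
 \psi_{k+1}(\lambda)=\psi_k\big(\lambda+(\eps_k-\eps_{k+1})\psi_{k+1}(\lambda)\big).
\end{equation}
Under \eqref{eq:busy}, the quantity $\lambda-\eps_k\psi_k(\lambda)$ is the same function of $\psi_k(\lambda)$ at every scale. That function is quadratic at the origin, which leads to $\lambda\approx m^2\psi+\chi\psi^2$ and hence to \eqref{eq:ABBM}.

The work lies in justifying independence. The stationary state has been prepared by all earlier avalanches, and it could in principle hold many regions on the verge of moving together. We exclude this by induction. If avalanches at one scale occupy a small part of the interaction range, then resampling the obstacles at one site has little effect, so the averaged response of a state to new load is concentrated. Its mean is known exactly by symmetry. The feedback at the next scale is then subcritical outside a few defects, and the avalanches of that scale are again small.

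The paper makes three contributions.
\begin{enumerate}[label=(\roman*)]
\item We prove an asymptotic quadratic equation for the Laplace exponent of $\nu_m$. It gives the exponent $3/2$, the cutoff scale $m^{-4}$ and the scaling function, with a single constant $\chi$ (Theorem~\ref{thm:main}(i) and Corollary~\ref{cor:tail}).
\item We prove that the height variance is bounded uniformly in $m$ (Theorem~\ref{thm:main}(ii)).
\item We bound the response of the interface conditionally on its past, along arbitrary adapted loadings (Proposition~\ref{prop:induction}). These bounds take the place of the branching property.
\end{enumerate}

Several tools come from earlier work. The exact mean response is the statistical tilt symmetry of the physics literature \cite{NarayanFisher,LeDoussalWiese}. Raising a cutoff on the interaction length is also the basis of the treatment of long-range percolation in \cite{HutchcroftLR}. Tolerating boundedly many defects per scale is standard in multiscale analysis since \cite{FrohlichSpencer}. In Section~\ref{sec:law} we record a whole family as one jump and identify its exponent from a fixed-point equation with a quadratic limit, as Wang, Xu and Zhu \cite{WXZ} do for Hawkes families, which are independent by construction.

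Section~\ref{sec:model} gives the assumptions and results. Section~\ref{sec:prelim} collects the basic properties of equilibria. Section~\ref{sec:regular} formulates the induction and derives concentration from it, and Section~\ref{sec:step} proves the induction step. Section~\ref{sec:law} identifies the avalanche law, and Section~\ref{sec:conclusion} discusses what remains open.

\section{Interface model and main results}\label{sec:model}

Write $|x|$ for the sup-norm on $\Z^d$, $B(y,r)$ for the corresponding closed ball, and $B(r):=B(0,r)$. For functions on $\Z^d$, write $|a|_1$ for the $\ell^1$ norm and $\ip{\cdot}{\cdot}$ for the usual pairing. The indicator of the site $z$ is $\1_z$. Kernels act by convolution.

We assume that $\cJ$ is a symmetric probability kernel with $\cJ(0)=0$ and
\begin{equation}\label{eq:kernel}
 C_0^{-1}\le \ell^d\,(1+|x|/\ell)^{d+\alpha}\,\cJ(x)\le C_0,\qquad x\ne0 .
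\end{equation}
For the strengths, we assume that $\bar\mu(\theta):=\mu((\theta,\infty))$ is finite and positive, and that
\begin{equation}\label{eq:hazard}
 \kappa:=-(\log\bar\mu)'\ \text{ is Lipschitz on }\R,
 \qquad 0<\kappa_-\le\kappa\le\kappa_+<\infty .
\end{equation}
The basic example is $\mu(\mathrm d\theta)=e^{-\theta}\dd\theta$. We take $m\in(0,1/2]$.

Call a function on $\Z^d$ \textit{tempered} if it is $O(\log(2+|x|))$. Lemma~\ref{lem:least} shows that \eqref{eq:equilibrium} has a least tempered solution $u(f)$. For a finitely supported load $a\ge0$, let $S(a):=|u(a)-u(0)|_1$. The process $t\mapsto S(t\1_0)$ is nondecreasing and has stationary increments. The \textit{avalanche measure} $\nu_m$ is the intensity of its jump sizes per unit of $t$, and
\[
 \psi^{(m)}(\lambda):=\int_0^\infty(1-e^{-\lambda s})\,\nu_m(\mathrm ds).
\]
By Lemma~\ref{lem:measure}, $\nu_m$ is finite and has first moment $m^{-2}$. Every other finitely supported driving profile gives the same measure per unit of total load.

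\begin{theorem}\label{thm:main}
For every $\alpha_*<4$ there is $\Theta<\infty$ with the following property. Let $0<\alpha\le\alpha_*$ and $d\ge\Theta\alpha$, and assume \eqref{eq:kernel}--\eqref{eq:hazard} with $\ell\ge\ell_0(d,\alpha,\alpha_*,C_0,\mu)$.
\begin{enumerate}[label=(\roman*)]
\item There is $\chi\in(0,\infty)$ such that, as $\lambda\downarrow0$ and $m\downarrow0$ at arbitrary relative rates,
\begin{equation}\label{eq:quadratic}
 \lambda=m^2\psi^{(m)}(\lambda)+(\chi+o(1))\,\psi^{(m)}(\lambda)^2 .
\end{equation}
\item $\sup_{0<m\le1/2}\Var\big(u_0(0)\big)<\infty$.
\end{enumerate}
\end{theorem}

Inverting \eqref{eq:quadratic} gives the power law and its cutoff in one formula.

\begin{corollary}\label{cor:tail}
Under the hypotheses of Theorem~\ref{thm:main}, if $s\to\infty$ and $m^4s\to x\in[0,\infty)$, then
\begin{equation}\label{eq:tail}
 \sqrt s\;\nu_m\big((s,\infty)\big)\longrightarrow
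 \frac1{\sqrt{4\pi\chi}}\int_1^\infty t^{-3/2}e^{-xt/(4\chi)}\dd t .
\end{equation}
In particular, $\nu_m((s,\infty))\sim(\pi\chi s)^{-1/2}$ whenever $1\ll s\ll m^{-4}$.
\end{corollary}

\begin{proof}
By \eqref{eq:quadratic}, for every $\lambda>0$,
\[
 \sqrt s\,\psi^{(m)}(\lambda/s)\longrightarrow
 \frac{\sqrt{x+4\chi\lambda}-\sqrt x}{2\chi}
 =\int_0^\infty(1-e^{-\lambda t})\frac{t^{-3/2}e^{-xt/(4\chi)}}{\sqrt{4\pi\chi}}\dd t .
\]
After division by $\lambda$, the left side is the Laplace transform of $t\mapsto\sqrt s\,\nu_m((st,\infty))$. The continuity theorem \cite[Section~XIII.1]{Feller} gives vague convergence of the measures with these densities. The densities are monotone and the limiting density is continuous, so they converge at $t=1$.
\end{proof}

\begin{remark}\label{rem:scope}
The theorem covers every $d\ge1$ when $\alpha$ is small. In high dimensions it covers $\alpha\in(2,4)$, where $\cJ$ has finite variance. Our value of $\Theta$ exceeds $10^7$ and has not been optimized.
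\end{remark}

\section{Equilibria, explorations and scales}\label{sec:prelim}

Constants $C$ may depend on $d,\alpha,\alpha_*,C_0,\mu$, but not on $\ell$, $m$ or the scale.

\subsection{Least equilibria}

The process $r\mapsto r-T_x(r)$ is stationary, and
\begin{equation}\label{eq:one-site}
 \PP\big(r-T_x(r)\le t\big)=\exp\Big(-\int_t^\infty\bar\mu\Big).
\end{equation}
By \eqref{eq:hazard}, both tails of this law are at most exponential. Since $T_x$ is monotone, the same holds for the supremum of $|r-T_x(r)|$ over a unit interval.

Let $\Lambda\subset\Z^d$, and let $H$ be a matrix on $\Lambda$ with $0\le H(x,y)\le\cJ(x-y)$ and row sums at most $1-\eps<1$. Put $G:=(I-H)^{-1}$. We call $Gf$ the \textit{reference} of the load $f$.

\begin{lemma}\label{lem:least}
Almost surely, for every tempered $f$ there is a least tempered $u=u_H(f)$ with $u\ge T(f+Hu)$. It satisfies equality and is nondecreasing in $f$. Moreover:
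\begin{enumerate}[label=(\roman*)]
\item If $H=H_1+H_2$ with $H_1,H_2\ge0$, then $u_H(f)=u_{H_1}(f+H_2u_H(f))$.
\item For deterministic $f$, the law of $(u(f+a)-Gf)_a$ does not depend on $f$. Hence neither does the law of the stress $\sigma(f):=f+Hu(f)-u(f)$, and $\E[u(f+a)-u(f)]=Ga$.
\item For deterministic $f$, $\PP(|u_x(f)-(Gf)_x|>t/\eps)\le C\eps^{-1}e^{-t/C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v:=Gf$ and $\zeta_x:=\sup_r\{|r-T_x(r)|-\frac\eps2|r-v_x|\}$. Summing over unit intervals gives $\E e^{\zeta_x/C}\le C/\eps$. Thus $\zeta$ is almost surely tempered for $f=0$, and then for all tempered $f$. We have
\[
 f+Hu=v+H(u-v),\qquad |T_x(v_x+t)-v_x|\le\zeta_x+(1+\eps/2)|t|.
\]
Set $g:=\sum_{j\ge0}((1+\eps/2)H)^j\zeta$, which is tempered. Then $v+g$ is a supersolution. Every tempered supersolution satisfies $(v-u)_+\le\zeta+(1+\eps/2)H(v-u)_+$, so $u\ge v-g$. By monotonicity, the infimum of the tempered supersolutions is a fixed point, and it is nondecreasing in $f$. The weights in $g$ sum to at most $2/\eps$, so Jensen's inequality gives (iii). Translating $\Pi_x$ by $v_x$ gives (ii).

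For measurability, let $u^-$ be the least solution for the left-continuous version of $T$. It is an increasing limit of iterates from $v-g$. Since $u^-(f)\le u(f)\le u^-(f+t)$ for $t>0$, property (ii) for $u^-$ shows that $u(f)=u^-(f)$ almost surely.

In (i), the right side is at most $u_H(f)$. It is therefore a supersolution for $H$, which gives equality.
\end{proof}

A special case of (i) is the \textit{restriction property}. On $B\subset\Lambda$, the function $u=u_H(f)$ is the least equilibrium in $B$ for the load $f+H(u\1_{\Lambda\setminus B})$.

\subsection{States and explorations}

Given $T_x$ on $(-\infty,r]$, the current obstacle has strength conditioned to exceed $\sigma=r-T_x(r)$, and the obstacles ahead are unexplored. The stress of a single site is therefore Markov as its argument grows. It jumps at rate $\kappa(\sigma)$, and the length of the jump of $T_x$ is the first point of a Poisson process with intensity $\bar\mu(\sigma-t)\dd t$. Two such intensities differ by a factor of at most $e^{\kappa_+|\sigma-\tilde\sigma|}$. The jump kernel $\pi_\sigma$, of mass $\kappa(\sigma)$, thus satisfies
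\begin{equation}\label{eq:kernel-TV}
 \|\pi_\sigma-\pi_{\tilde\sigma}\|_{\mathrm{TV}}\le C|\sigma-\tilde\sigma|.
\end{equation}

Let $\Lambda$ be finite. A \textit{state} is a pair $(\cG,f)$, consisting of a $\sigma$-field and a $\cG$-measurable load, with the following two properties. The vector $r:=f+Hu(f)$ and the paths $T_x|_{(-\infty,r_x]}$ are $\cG$-measurable. Given $\cG$, the futures $T_x(r_x+\cdot)-T_x(r_x)$ are independent and follow the Markov dynamics started from $\sigma_x(f)$. We write $\PP_\sigma$ for this law of the futures. The \textit{response} $u(f+a)-u(f)$ to a load $a\ge0$ is a function of the futures.

A deterministic load, with the $\sigma$-field generated by $r$ and these paths, is a state. To see this, iterate $r\mapsto r\vee(f+HT(r))$ from $Gf-t$, and apply the Markov property at each step. The iteration is bounded, so it ends after finitely many jumps. It ends at $f+Hu(f)$ with probability tending to one as $t\to\infty$.

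An \textit{exploration} starts from a state and increases the load predictably at bounded speed. When this makes a site $z$ jump, the system relaxes at once: displacements are passed on as load through $H$ until none remains. We call $z$ the \textit{seed} and the total displacement $\av\in\R_+^\Lambda$ an avalanche. Relaxation never passes a supersolution, so it ends at the least equilibrium. By the strong Markov property, an exploration $(\cG_t,f_t)$ is a state at every stopping time.

Avalanches with seed $z$ have compensator $\cN^z_\sigma(\mathrm d\av)\dd f_t(z)$, where $\sigma$ is the current stress and $\cN_\sigma^z$ has mass $\kappa(\sigma_z)$. Put $\cN^q_\sigma:=\sum_zq_z\cN_\sigma^z$. For symmetric $H$, deterministic $f$ and $q,\varphi\ge0$, Lemma~\ref{lem:least}(ii) gives
\begin{equation}\label{eq:mean-response}
 \E\,\cN^q_{\sigma(f)}\big(\ip\varphi\av\big)=\ip q{G\varphi}.
\end{equation}

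The next lemma says that an exploration cannot make rare events in disjoint regions likely at the same time.

\begin{lemma}\label{lem:product}
Let $Y_1,\dots,Y_j\ge0$ be integrable functions of the paths $T_x$ in disjoint sets of sites. Along an exploration, let $M_i(t):=\E[Y_i\mid\cG_t]$ and $M_i(\infty):=Y_i$. Then
\[
 \PP\Big(\sup_{t\le\infty}M_i(t)>\tfrac12\text{ for all }i\Bigm|\cG_0\Big)\le2^j\prod_iM_i(0).
\]
\end{lemma}

\begin{proof}
Let $\cG_\infty$ contain all information. The paths $T_x$ are conditionally independent given $\cG_t$, so the product of any subfamily of the $M_i$ is a martingale. Stop each $M_i$ when it first exceeds $1/2$. Between successive stopping times, the product of the stopped processes is a known factor times such a martingale. It is therefore a martingale itself, and Markov's inequality applies.
\end{proof}

We also use a standard exponential bound. Let $V$ be an increasing pure-jump process started at zero, with jumps at most $j$ and continuous compensator $\widetilde V$. For $0<\vartheta\le1$, the process $\exp\{\vartheta(V-(1+\vartheta)\widetilde V)/j\}$ is a supermartingale, since $e^x-1\le(1+\vartheta)x$ on $[0,\vartheta]$. Hence
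\begin{equation}\label{eq:Bennett}
 \PP\big(V_\infty>(1+\vartheta)\widetilde V_\infty+js/\vartheta\big)\le e^{-s}.
\end{equation}

\subsection{Scales and locality}

We may assume $\alpha_*\ge2$. Fix $\alpha_*/2<\gamma_0<\gamma_1<\gamma<2$, and set
\[
 \eta:=\frac{2-\gamma}{400},\quad A:=\frac{20}\eta,\quad
 N:=\Big\lceil\frac{14A}\eta\Big\rceil,\quad
 M:=\frac{6(4AN+8A)}\eta,\quad \Theta:=\frac{24A}\eta .
\]
Let $\rho_k:=\ell^{A^k}$. The \textit{level-$k$} system has kernel $J_0:=0$ and $J_k:=J\1_{B(\rho_k)}$ for $k\ge1$. Its dissipation is $\eps_k:=1-|J_k|_1$. At a finite level we also allow $m=0$. We usually omit the index $k$, so that $J=J_k$ until Section~\ref{sec:law}, and we mark level $k+1$ by a prime. Define
\[
 n:=\rho^d,\quad R:=\lceil\rho^\gamma\rceil,\quad L:=\rho^{\gamma_1},\quad
 W:=\rho^{2\alpha},\quad K:=n^\eta,\quad\delta:=K^{-190}.
\]
Here $R$ is a block size, $L$ a buffer width, $W$ a bound on heights, $K$ a bound on avalanche sizes, and $\delta$ a tolerance for loads. Let $Q:=J'-J$ and $\Delta:=|Q|_1=\eps-\eps'$. From now on $\ell$ is large. Then \eqref{eq:kernel} and $d\ge\Theta\alpha$ give
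\begin{equation}\label{eq:scales}
 \eps\ge\Delta\ge\rho^{-\alpha},\quad
 \frac{W'}{\eps'}\le K^{1/8},\quad
 R^d\le Cn^2K^{-400},\quad
 K^{400}\le n,\quad K'=n^{20},\quad |B(6R')|\le n^{2A}.
\end{equation}

A quantity is \textit{negligible} if it is $O(\rho^{-p})$ for every $p$, and \textit{tiny} if it is $O(\exp(-\rho^{1/C}))$. Both notions are uniform in $k$, $\ell$ and $m$, and are unchanged if $\rho$ is replaced by $\rho'$.

By \eqref{eq:kernel}, $\sum_x|x|^2J(x)\le C\eps\rho^{\alpha\vee2}\log\rho$. Since $J$ is symmetric and has range $\rho$, it follows that for each coordinate $i$,
\begin{equation}\label{eq:decay}
 \sum_xJ(x)e^{\pm x_i/\rho^{\gamma_0}}\le1-\tfrac78\eps,
 \qquad\text{and hence}\qquad
 G(x)\le\frac2\eps e^{-|x|/\rho^{\gamma_0}} .
\end{equation}
In particular, $G$ has tiny mass outside $B(L/2)$. The Green function of a subset is bounded by that of $\Z^d$.

For $t\le1$, the mean number of jumps of $T_x$ of length at most $t$ in a unit interval is at most $\kappa_+t\,\E\bar\mu(-T_x(0)-1)\le Ct$, by \eqref{eq:one-site}. Consider polynomially many sites and intervals of polynomial length in $\rho$. Outside a negligible event,
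\begin{equation}\label{eq:min-jump}
 \text{every jump there has length greater than }e^{-\log^2\rho}.
\end{equation}
Thus a displacement with tiny mean vanishes outside a negligible event. This gives exact locality. Write $u^\Lambda[v]$ for the least equilibrium in $\Lambda$ whose load has reference $v$.

\begin{lemma}\label{lem:local}
Let $\Lambda\supset B:=B(5R)$, and let $v$ be deterministic and tempered. Outside a negligible event, $u^\Lambda[v]=u^B[v]$ on $B(4R)$, uniformly in $\Lambda$ and $v$.
\end{lemma}

\begin{proof}
Let $\partial B:=B\setminus B(5R-\rho)$. By Lemma~\ref{lem:least}(iii), $|u^\Lambda[v]-v|\le W$ on $\Lambda\cap B(6R)$ outside a negligible event. By the restriction property, both equilibria then lie between the equilibria in $B$ with loads $(I-J)v\pm W\1_{\partial B}$, where $J$ is restricted to $B$. The difference of these two has mean $2WG\1_{\partial B}$, which is tiny on $B(4R)$.
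\end{proof}

\section{Regular states and concentration}\label{sec:regular}

In this section the level is $k$ and the domain is $B=B(5R)$. For $E\subset\Z^d$, let $D^E$ be the response in $B$ to the load $WJ\1_E$, and write $D^z:=D^{\{z\}}$. This is the effect of pushing every site of $E$ forward by $W$. Let
\[
 \cQ:=\{q:\ 0\le q\le n^{-1}\1_{B(2R)},\ |q|_1\le1\}.
\]
Given a function $h\ge0$ with $|h|_1\le K$, call $\sigma\in\R^B$ \textit{regular} if the following three conditions hold.
\begin{enumerate}[label=(R\arabic*)]
\item For every $z\in B$, $\ \PP_\sigma\big(|D^{\{z\}\cup B^c}\1_{B(4R)}|_1>K\big)\le n^{-M}$.
\item For every $q\in\cQ$ and every $\omega\ge0$,
\[
 \sum_zq_z\Big(\PP_\sigma\big(D^z\not\equiv0\text{ off }B(3R)\big)
 +\E_\sigma\big[1\wedge\ip\omega{D^z}\big]\Big)
 \le\frac Kn+\ip{\1_{B(3R)}(h*q)}\omega .
\]
\item $\PP_\sigma\big(D^{B(2R)^c}\not\equiv0\text{ on }B(R)\big)\le n^{-M}$.
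\end{enumerate}
Informally, avalanches are small, they are not drawn to particular sites, and they do not enter from outside.

For $v\in\R^B$, a load is \textit{$v$-admissible} if it lies between the two loads
\begin{equation}\label{eq:window}
 f^\pm:=(I-J)v\pm(\delta+W\1_{\partial B}).
\end{equation}
The main estimate of the paper says that an irregular admissible state is witnessed by a local random variable with very small mean.

\begin{proposition}\label{prop:induction}
At every level $k$ there is a deterministic $h\ge0$ with $|h|_1\le K$ such that the following holds. For each $v\in\R^B$ there is a function $Y\ge0$ of $(T_x)_{x\in B}$, with $\E Y\le n^{-M}$, such that for every state $(\cG,f)$ in $B$ the stress $\sigma(f)$ is regular almost surely on
\[
 \{f\text{ is $v$-admissible}\}\cap\{\E[Y\mid\cG]<1\}.
\]
\end{proposition}

At level zero all the $D^E$ vanish, so we may take $h=0$ and $Y=0$. In the rest of this section and in Section~\ref{sec:step}, we assume the proposition at level $k$. A deterministic load is admissible for its own reference, so its stress is regular with probability at least $1-n^{-M}$.

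We will repeatedly use the following \textit{domination}. Suppose that the seed of an avalanche lies in $E$, that $E$ contains all sites of the domain outside $B$, and that the sites of $E\cap B(6R)$ have so far moved by at most $W$. Then the displacement so far is at most $D^E$ on $B\setminus E$. Here $D^E$ uses the same futures, except for an independent one at the seed. This is a direct consequence of monotonicity.

Let $\overline\cN{}^q_\sigma$ be the restriction of $\cN^q_\sigma$ to $\{\av\le W\}$. The next lemma shows that it depends only weakly on each stress.

\begin{lemma}\label{lem:TV}
For $q\in\cQ$, put $\tilde q:=q+WJq+J(\1_{B(3R)}(h*q))$. If $\sigma$ is regular, then for every $\tilde\sigma\in\R^B$,
\[
 \big\|\overline\cN{}^q_\sigma-\overline\cN{}^q_{\tilde\sigma}\big\|_{\mathrm{TV}}
 \le C\big(K/n+\ip{\tilde q}{|\sigma-\tilde\sigma|}\big).
\]
Moreover, $|\tilde q|_1\le3K$ and $\tilde q\le3Kn^{-1}\1_{B(3R+\rho)}$.
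\end{lemma}

\begin{proof}
Put $\omega:=|\sigma-\tilde\sigma|$. By \eqref{eq:kernel-TV}, the seed jumps at $z$ can be matched except on mass $C\omega_z$. Relax both systems in the same order, coupling their jumps maximally, and stop if a displacement exceeds $W$. While all jumps agree, the stress difference stays equal to $\sigma-\tilde\sigma$. The coupling therefore fails at rate at most $C\omega_x$ per unit of load received by $x$.

By domination, the loads received are at most $J(D^z+W\1_z)$. An event with accumulated hazard at most $X$ has probability at most $2\E[1\wedge X]$. Hence the coupling fails after the seed with probability at most
$CW(J\omega)_z+C\E_\sigma[1\wedge\ip{J\omega}{D^z}]$.
Summing against $q$ and using (R2) proves the estimate. The bounds on $\tilde q$ are immediate.
\end{proof}

Resampling now gives concentration, uniformly over the window \eqref{eq:window}.

\begin{lemma}\label{lem:concentration}
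Each of the following statements fails with probability at most $CK^{-M/2}$.
\begin{enumerate}[label=(\roman*)]
\item For given deterministic $f$ and $0\le\varphi\le n^{-1}\1_{B(4R)}$ with $|\varphi|_1\le1$,
\[
 |\ip\varphi{u(f)-\E u(f)}|\le K^{-198}.
\]
\item For given $v$, $q\in\cQ$ and Borel $g:\R_+^B\to[0,1]$, put
$Z(\sigma):=\overline\cN{}^q_\sigma\big(g;\ \av=0\text{ off }B(3R)\big)$, and let $\bar Z$ be its mean at a deterministic load. Then
\begin{equation}\label{eq:Z}
 |Z(\sigma(f))-\bar Z|\le K^{-180}
\end{equation}
for all $v$-admissible $f$ simultaneously.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a deterministic $f$, and let a superscript $y$ indicate that $T_y$ has been resampled. Outside a negligible event, $u^y_y\le u_y+W$. The restriction property on $B\setminus\{y\}$ then gives $u^y\le u(f+WJ\1_y)$ off $y$. Apply (R1), and exchange the roles of $u$ and $u^y$. With probability at least $1-Cn^{-M}$, the stress $\sigma(f)$ is regular and
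\[
 |(u-u^y)\1_{B(4R)}|_1\le3K .
\]
On this event $X:=\ip\varphi u$ satisfies $|X-X^y|\le3K/n$, and Lemma~\ref{lem:TV} gives $|Z-Z^y|\le CK^2/n$. In any case $\|X-X^y\|_M\le CW$ and $Z\le\kappa_+$. With $p:=M/2$, H\"older's inequality gives
\[
 \|X-X^y\|_p\le CK/n,\qquad\|Z-Z^y\|_p\le CK^2/n .
\]
Reveal the paths $T_y$ one at a time. Burkholder's square-function inequality \cite{Burkholder}, followed by the inequalities of Minkowski and Jensen, gives
\begin{equation}\label{eq:ES}
 \|X-\E X\|_p\le C\Big(\sum_{y\in B}\|X-X^y\|_p^2\Big)^{1/2}
 \le\frac{CKR^{d/2}}n\le CK^{-199}.
\end{equation}
Likewise $\|Z-\bar Z\|_p\le CK^{-198}$. Markov's inequality proves (i). It also gives $|Z(\sigma(f^-))-\bar Z|\le K^{-197}$ with the required probability.

For every admissible $f$, monotonicity gives
\[
 |\sigma(f)-\sigma(f^-)|\le2\delta+(I+J)\big(u(f^+)-u(f^-)\big)
 \quad\text{on }B(3R+\rho).
\]
On $B(4R)$ the mean of $u(f^+)-u(f^-)$ is at most $3\delta/\eps\le K^{-189}$. Apply (i) at $f^\pm$ with $\varphi=(I+J)\tilde q/(6K)$. This bounds $\ip{\tilde q}{|\sigma(f)-\sigma(f^-)|}$ by $CK^{-188}$ for all admissible $f$. Lemma~\ref{lem:TV}, applied at $\sigma(f^-)$, proves (ii).
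\end{proof}

We finally transfer these estimates to a finite domain $\Lambda\supset B(6R)$. Call an avalanche in $\Lambda$ \textit{capped} if it is at most $W$ on $B(6R)$. Suppose that $\sigma|_B$ is regular and $q\in\cQ$. The avalanche computed in $B$ alone is at most the avalanche in $\Lambda$, and the two are equal if the former vanishes off $B(3R)$. Domination, (R2) and (R1) therefore give, for avalanches in $\Lambda$,
\begin{equation}\label{eq:transfer}
\begin{aligned}
 \cN^q_\sigma\big(\text{capped},\ \av\not\equiv0\text{ off }B(3R)\big)&\le CK/n,\\
 \cN^q_\sigma\big(\text{capped},\ |\av\1_{B(4R)}|_1>2K\big)&\le Cn^{-M}.
\end{aligned}
\end{equation}
Let $0\le\varphi\le\1_{B(R)}$, and suppose that \eqref{eq:Z} holds at $\sigma|_B$ for $g=1\wedge(\ip\varphi\av/(2K))$. By \eqref{eq:mean-response}, $2K\bar Z\le\ip q{G\varphi}$. Together with \eqref{eq:transfer}, this yields
\begin{equation}\label{eq:linear}
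 \cN^q_\sigma\big(\ip\varphi\av;\ \text{capped}\big)\le\ip q{G\varphi}+K^{-170}.
\end{equation}

\section{Multiscale cluster proof}\label{sec:step}

We now prove Proposition~\ref{prop:induction} at level $k+1$. Let $\Lambda:=B(5R')$ and $\partial\Lambda:=\Lambda\setminus B(5R'-\rho')$, and fix $v\in\R^\Lambda$. Write $u$ and $u'$ for the equilibria in $\Lambda$ at levels $k$ and $k+1$. By Lemma~\ref{lem:least}(i),
\begin{equation}\label{eq:feedback}
 u'(F)=u\big(F+Qu'(F)\big).
\end{equation}

Tile $\Z^d$ by the cubes $\square_b:=B(b,R)$, $b\in(2R+1)\Z^d$, and identify a cube with its center. A cube is \textit{interior} if $B(b,6R)\subset\Lambda$. A family of cubes is \textit{separated} if its centers are more than $10R$ apart, so that the boxes $B_b:=B(b,5R)$ are disjoint. All notions of Section~\ref{sec:regular} are translated to $B_b$.

By \eqref{eq:kernel}, each point in the support of $Q$ has at least $n/C$ points within distance $\rho$ at which $Q$ is comparable. Hence, for a constant $C_1$,
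\begin{equation}\label{eq:q}
 Q(y-\cdot)\1_{B(b,2R)}=c_{y,b}\,q_{y,b},
 \qquad c_{y,b}:=C_1\sum_{z\in B(b,3R)}Q(y-z),
\end{equation}
where $q_{y,b}$ belongs to the translate of $\cQ$. Note that $\sum_bc_{y,b}\le C\Delta$.

\subsection{Barriers for the feedback load}

We first trap the random load in \eqref{eq:feedback} between deterministic ones. Let $E$ be one of the sets
\[
 \{z\}\cup\Lambda^c\ \ (z\in\Lambda),\qquad
 \{z\}\ \ (z\in B(2R')),\qquad B(2R')^c,\qquad\varnothing .
\]
Let $\mathcal I$ be a set of at most $2N$ interior cubes. Let $\Lambda_{\mathcal I}$ and $\Lambda_\partial$ be the $12R$-neighborhoods of $\mathcal I$ and of $\Lambda^c$. Define
\[
 a:=n^{-1/2}+W'\1_{\partial\Lambda}+W'J'\1_E,\qquad
 s:=K^{-197}+WQ(\1_{\Lambda_{\mathcal I}}+\1_{\Lambda_\partial}).
\]
With all matrices restricted to $\Lambda$, put $F^\pm:=(I-J')v\pm a$ and
\begin{equation}\label{eq:barriers}
 f_0^\pm:=F^\pm+Qv\pm K,\qquad
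 f_{j+1}^\pm:=F^\pm+Q\,\E u(f_j^\pm)\pm s,\qquad 0\le j<\lceil K\rceil .
\end{equation}
We call all these loads, for all choices of $E$ and $\mathcal I$, the \textit{barriers}. The last pair in \eqref{eq:barriers} is denoted by $f_*^\pm$.

Call an interior cube $b$ \textit{defective} if, for some barrier $f$ and some $x,y\in B(6R')$, one of the following instances of Lemma~\ref{lem:concentration} fails in $B_b$:
\begin{itemize}
\item part (i) for $u^{B_b}[Gf]$, with $\varphi=q_{y,b}\1_{\square_b}$;
\item part (ii) for the reference $Gf$, with $q=q_{y,b}$ and $g=1\wedge(\ip\varphi\av/(2K))$, where $\varphi=w_x\1_{\square_b}/\max_{\square_b}w_x$.
\end{itemize}
The deterministic weights $w_x>0$ are defined in \eqref{eq:w} below. Let $Y_b$ be the indicator that $b$ is defective, plus the sum over barriers $f$ of the variables supplied by Proposition~\ref{prop:induction} in $B_b$ for the reference $Gf$. Then $Y_b$ depends only on $(T_x)_{x\in B_b}$. There are at most $n^{4AN+7A}$ choices of $(f,x,y)$, so
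\begin{equation}\label{eq:Yb}
 \E Y_b\le n^{4AN+8A-\eta M/2}=n^{-\eta M/3}.
\end{equation}

Let $\Omega$ be the event on which the following hold for all choices of $E$ and all barriers $f$:
\begin{itemize}
\item $|u(f)-Gf|\le W/4$ and $|u'(F^\pm)-v|\le K/4$ on $\Lambda$;
\item $u(f)=u^{B_b}[Gf]$ on every interior cube $\square_b$;
\item \eqref{eq:min-jump} holds for $T_x$ on $[v_x-K,v_x+K]$, for each $x\in\Lambda$.
\end{itemize}
Since $G'a\le3K^{1/8}$, Lemmas~\ref{lem:least} and~\ref{lem:local} show that $\PP(\Omega^c)$ is negligible.

\begin{lemma}\label{lem:barrier}
Suppose that $\Omega$ holds and that every defective cube has its center within $10R$ of $\mathcal I$. Then
\[
 f_*^-\le F^-+Qu'(F^-)\le F^++Qu'(F^+)\le f_*^+ .
\]
\end{lemma}

\begin{proof}
We claim that $|Q(u(f)-\E u(f))|\le s$ for every barrier $f$. The cubes that are defective or not interior lie in $\Lambda_{\mathcal I}\cup\Lambda_\partial$, where we use $|u(f)-\E u(f)|\le W$. At a site $y$, each other cube contributes at most $c_{y,b}K^{-198}$, plus a negligible difference between the local and global means. The claim follows.

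The asserted inequalities hold with $f_0^\pm$ in place of $f_*^\pm$. If they hold for $f_j^\pm$, then \eqref{eq:feedback} gives $u'(F^-)\ge u(f_j^-)$ and $u'(F^+)\le u(f_j^+)$. By the claim, they then hold for $f_{j+1}^\pm$.
\end{proof}

The two final barriers are close to each other outside a small set. Indeed, the gaps $e_j:=f_j^+-f_j^-\ge0$ satisfy $e_{j+1}=2(a+s)+QGe_j$. The rows of $QG$ sum to at most $\Delta/\eps\le1-\eps'$, and $G\sum_{i\ge0}(QG)^i=G'$. Therefore
\begin{equation}\label{eq:gap}
 f_*^+-f_*^-\le G(f_*^+-f_*^-)\le2G'(a+s)+\text{tiny}.
\end{equation}
The constant parts of $a$ and $s$ contribute at most $\delta/4$. To account for the other parts, we define three sets, using the kernels on $\Z^d$:
\begin{itemize}
\item $U_{\mathcal I}$ is the $20R$-neighborhood of $\mathcal I\cup\{WG'Q\1_{\Lambda_{\mathcal I}}>\delta/16\}$;
\item $U_0$ is the $20R$-neighborhood of $\{0\}\cup\{W'G'J'\1_0>\delta/16\}$;
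\item $U_\partial$ is the $2L'$-neighborhood of $\Lambda^c$, or of $E$ when $E=B(2R')^c$.
\end{itemize}
Each of the two potentials has $\ell^1$ norm at most $CKR^d$. Markov's inequality, \eqref{eq:scales} and \eqref{eq:decay} give
\begin{equation}\label{eq:U}
 |U_{\mathcal I}|,\ |U_0|\le n^4,\qquad
 U_{\mathcal I}\subset\mathcal I+B(2L'),\qquad U_0\subset B(2L').
\end{equation}
Put $U:=U_{\mathcal I}\cup(z+U_0)\cup U_\partial$, omitting the middle set when $E$ involves no site $z$. Then $E\subset U$. Every cube that meets $U^c$ is interior, has its center more than $10R$ from $\mathcal I$ and from $E$, and satisfies
\begin{equation}\label{eq:narrow}
 G(f_*^+-f_*^-)\le\delta\quad\text{on }B(b,6R).
\end{equation}

\subsection{A subcritical exploration}

We next construct a weight that the mean feedback contracts. On $\Z^d$, let
\begin{equation}\label{eq:w}
 P:=QG+\tfrac{\eps'}2Q,\qquad
 w:=\sum_{j\ge0}\big((1+\eps'/8)P\big)^je^{-|\cdot|/R},\qquad w_x:=w(\cdot-x).
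\end{equation}
Let a hat denote the sum of a kernel against $\exp(\pm x_i/\rho'^{\gamma_0})$. By \eqref{eq:decay} at level $k+1$,
\[
 \hat Q\hat G=1-\frac{1-\hat J'}{1-\hat J}\le1-\tfrac78\eps',
 \qquad\text{so}\qquad(1+\eps'/8)\hat P\le1-\eps'/4 .
\]
Convolution preserves the logarithmic Lipschitz constant of a positive function. Consequently,
\begin{equation}\label{eq:w-properties}
\begin{gathered}
 Pw\le(1-\eps'/9)w,\qquad w(0)\ge1,\qquad|w|_1\le n^2,\\
 w(x)\le e^{|x-y|/R}w(y),\qquad w(x)\le n^2\exp(-|x|/\rho'^{\gamma_0}).
\end{gathered}
\end{equation}

Let $(\cG,F)$ be a level-$(k+1)$ state in $\Lambda$, and work on the event that $F$ is $v$-admissible. By \eqref{eq:feedback}, $(\cG,F+Qu'(F))$ is a level-$k$ state. We compute the level-$(k+1)$ response to $W'J'\1_E$ by the following level-$k$ exploration.

In a first phase, add the load $W'J\1_E$. In a second phase, repeatedly choose a site $y\in B(6R')$ whose displacement has not yet been passed on through $Q$, and add the load $Q(y-\cdot)$ for each unit of that displacement. The push $W'\1_E$ counts as displacement here. Let $D_t$ be the displacement made by time $t$, and $p_t$ the amount passed on, so that $p_t\le D_{t-}+W'\1_E$. The exploration ends after finitely many avalanches, and $D:=D_\infty$ is the required response. Its load always lies between $F^-+Qu'(F^-)$ and $F^++Qu'(F^+)$.

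Put $M_b(t):=\E[Y_b\mid\cG_t]$ and $M_b(\infty):=Y_b$. Call an interior cube \textit{bad} if $\sup_{t\le\infty}M_b(t)>1/2$. Defective cubes are bad. Call an interior cube \textit{sound} at time $t$ if, just before $t$, we have $M_b<1$ and the state restricted to $B_b$ is $Gf$-admissible for some barrier $f$.

For almost every $t$, the stress in the box of a sound cube is regular, by Proposition~\ref{prop:induction} at level $k$. It also satisfies \eqref{eq:Z} for all the listed tests. Indeed, a failure would be $\cG_t$-measurable and would make the cube defective, forcing $M_b(t)\ge1$.

Consider an avalanche that moves some site of $\square_b$, at a time when $b$ is sound, and that is at most $W$ on $B(b,6R)$.
\begin{itemize}
\item If its seed lies in $B(b,2R)$ and it occurs in the second phase, we call its displacement in $\square_b$ \textit{ordinary}.
\item If its seed lies outside $B(b,2R)$, we say that an \textit{intrusion} occurs at $b$.
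\end{itemize}
Let $O_t$ be the total ordinary displacement, and let $X_t:=D_t-O_t+W'\1_E$ be the remainder. The next lemma shows that the ordinary part is subcritical and that the remainder is localized.

\begin{lemma}\label{lem:exploration}
The exploration has the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $x\in\Lambda$, the compensator of $\ip{w_x}{O_t}$ is at most $(1-\eps'/9)\ip{w_x}{O_{t-}+X_{t-}}$.
\item Suppose that $\Omega$ holds and every bad cube has its center within $10R$ of $\mathcal I$. Then $X_\infty\le K$ and $D\le K$. Every cube meeting $U^c$ is always sound, and all avalanches are capped there. The support of $X_\infty$ lies in the union of $U$ and the cubes with an intrusion.
\item Count intrusions until $\max_xD_t(x)$ first exceeds $K$. Given $\cG$, there is at least one with probability at most $Cn^{5A-M}$, and there are more than $C\log^2\rho$ with negligible probability.
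\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:linear} and \eqref{eq:q}, one unit of $p_t(y)$ contributes at most
\[
 \sum_b\Big(\ip{Q(y-\cdot)}{G(w_x\1_{\square_b})}+c_{y,b}K^{-170}\max_{\square_b}w_x\Big)
 \le(QGw_x)(y)+CK^{-170}(Qw_x)(y).
\]
Here we used that $w_x$ varies by a bounded factor on $B(b,3R)$. The right side is at most $(Pw_x)(y)$. Now use \eqref{eq:w-properties} and $p_t\le O_{t-}+X_{t-}$.

(ii) On $\Omega$ we have $D\le u'(F^+)-u'(F^-)\le K/2$, which gives the first two bounds. Let $\square_b$ meet $U^c$, and put $v_*:=Gf_*^-$. By Lemma~\ref{lem:barrier}, the current load $f_t$ lies between $f_*^-$ and $f_*^+$. By \eqref{eq:narrow}, the current equilibrium $u_t$ therefore satisfies $|u_t-v_*|\le W/4+\delta$ on $B(b,6R)$. So every avalanche is capped there. The restricted load in $B_b$ differs from the load with reference $v_*$ in $B_b$ by
\[
 (f_t-f_*^-)+J\big((u_t-v_*)\1_{\Lambda\setminus B_b}\big),
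\]
and is thus $v_*$-admissible. Since $b$ is not bad, it is always sound. Seeds of the first phase lie within $\rho$ of $E$, hence outside $B(b,2R)$. Every displacement in $\square_b$ is therefore ordinary or part of an intrusion.

(iii) Split the cubes into $C$ separated classes. Condition on the past and on the seed of an avalanche. By domination and (R3), the intrusions at the cubes of one class are contained in independent events of probability at most $n^{-M}$ each. There are at most $n^{2A}$ cubes, and the total load added is at most $n^{3A}$. This gives the first bound. If $V_t$ counts the intrusions in one class, then $e^{V_t}$ grows in conditional mean at relative rate at most
$\kappa_+((1+en^{-M})^{n^{2A}}-1)$ per unit of load. Hence $\E[e^{V_\infty}\mid\cG]\le2$, which gives the second bound.
\end{proof}

Let $\tau$ be a stopping time with $D_t\le K$ for $t<\tau$. Taking expectations in (i) and using $w(0)\ge1$, we obtain
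\begin{equation}\label{eq:first-moment}
 \E[O_\tau(x)\mid\cG]\le K\,\E\big[\ip{w_x}{X_{\tau-}}\bigm|\cG\big].
\end{equation}

\subsection{Regularity at the next scale}

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
Put $p_0:=n^{-\eta M/6}$ and
\[
 Y':=n^{2AM}\1_{\Omega^c}+\sum_{\{b_1,\dots,b_N\}}\ \prod_{i=1}^N\frac{Y_{b_i}}{p_0},
\]
where the sum runs over separated families of interior cubes. Our parameters satisfy
\begin{equation}\label{eq:p0}
 2n^{2A}p_0\le n^{-\eta M/7}\le n^{-3A},\qquad(2n^{2A}p_0)^N\le n^{-2AM}.
\end{equation}
By \eqref{eq:Yb} and independence, $\E Y'\le n^{-AM}=n'^{-M}$.

Work on the event that $F$ is $v$-admissible and $\E[Y'\mid\cG]<1$. All probabilities and expectations below are conditional on $\cG$. We have $\PP(\Omega^c)\le n'^{-2M}$. Call a cube \textit{suspect} if $M_b(0)\ge p_0$. By conditional independence, no $N$ suspect cubes are separated. Let $\mathcal I_0$ be a maximal separated family of suspect cubes, chosen $\cG$-measurably.

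For a given $E$, let $\mathcal I$ be the union of $\mathcal I_0$ and a maximal separated family of bad cubes that are not suspect. Every bad cube has its center within $10R$ of $\mathcal I$. By Lemma~\ref{lem:product} and \eqref{eq:p0}, $|\mathcal I|\le2N$ except with probability $n'^{-2M}$. Let $\Omega_1$ be the event that $\Omega$ holds, $|\mathcal I|\le2N$, and there are at most $C\log^2\rho$ intrusions. Then $\PP(\Omega_1^c)\le3n'^{-2M}$, and Lemma~\ref{lem:exploration}(ii) applies on $\Omega_1$.

\medskip\noindent\emph{Condition \textup{(R1)}.}
Take $E=\{z\}\cup\Lambda^c$ and $\bar w:=\sum_{x\in B(4R')}w_x$. Then $\1_{B(4R')}\le\bar w\le n^2$, and $\bar w$ has tiny mass on $U_\partial$. By \eqref{eq:U}, $\ip{\bar w}{X_\infty}\le n^7$ on $\Omega_1$.

The ordinary part of one avalanche is at most $W$ and lies within $3R$ of its seed. So the jumps of $V_t:=\ip{\bar w}{O_t}$ are at most $n^4$. Apply \eqref{eq:Bennett} with $\vartheta=\eps'/9$ and $s=\log^2\rho$, together with Lemma~\ref{lem:exploration}(i). On $\Omega_1$, outside a negligible event,
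\[
 V_\infty\le(1-\vartheta^2)(V_\infty+n^7)+n^5 .
\]
Hence $V_\infty\le n^8$, and $|D\1_{B(4R')}|_1\le n^8+n^7\le K'$.

\medskip\noindent\emph{Condition \textup{(R3)}.}
Take $E=B(2R')^c$. Consider $\lfloor R'/(20L')\rfloor$ disjoint concentric annuli of width $10L'$ in $B(3R'/2)\setminus B(R')$. On $\Omega_1$, the support of $X_\infty$ meets only $O(\log^2\rho)$ of them, by \eqref{eq:U}. So it misses at least one.

For each annulus $\mathcal A$, let $\tau_{\mathcal A}$ be the first time at which $X_t$ is nonzero somewhere on $\mathcal A$ or $\max D_t>K$. Let $x\in\mathcal A$ have distance at least $4L'$ from $\mathcal A^c$. By \eqref{eq:first-moment} and \eqref{eq:w-properties}, $\E O_{\tau_{\mathcal A}}(x)$ is tiny. Outside a negligible event, all these variables are smaller than $e^{-\log^2\rho}$, and on $\Omega$ they then vanish.

For the annulus missed by $X_\infty$ we have $\tau_{\mathcal A}=\infty$. Thus $D$ vanishes on its middle layer, which is wider than the range $\rho'$. No load is added inside that layer, so $D=0$ on $B(R')$.

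\medskip\noindent\emph{Condition \textup{(R2)}.}
Take $E=\{z\}$ with $z\in B(2R')$, and define
\[
 h':=2K^2\,w*\1_{U_0}+2K\1_{U_0},\qquad\Xi:=U_{\mathcal I_0}\cup B(3R')^c .
\]
Then $|h'|_1\le n^7\le K'$. Let $\Xi^+$ be the $10R$-neighborhood of $\Xi$. We construct events $\mathcal E_z$ on which $D$ vanishes on $\Xi$, such that
\begin{equation}\label{eq:Ez}
 \E[D(x);\mathcal E_z]\le h'(x-z),\qquad\sum_{z\in B(2R')}\PP(\mathcal E_z^c)\le n^{14}.
\end{equation}
This implies (R2), because $q\le1/n'$ and $2n^{14}\le K'$.

There are at most $n^{10}$ sites $z$ for which $z+U_0$ meets $\Xi^+$. For these, take $\mathcal E_z=\varnothing$. For any other $z$, let $\tau$ be the first time at which $\max D_t>K$, or $X_t$ is nonzero off $z+U_0$, or an avalanche is seeded in $\Xi^+$. Set $\mathcal E_z:=\{\tau=\infty,\ D=0\text{ on }\Xi\}$. By \eqref{eq:first-moment},
\[
 \E[(O_{\tau-}+X_{\tau-})(x)]\le h'(x-z),
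\]
which proves the first part of \eqref{eq:Ez}.

By Lemma~\ref{lem:product}, \eqref{eq:p0} and Lemma~\ref{lem:exploration}(iii), with probability at least $1-n^{-2A}$ the event $\Omega$ holds, every bad cube is suspect, and there is no intrusion. In that case each site moved by an avalanche lies in $\Xi$, in $z+U_0$, or within $3R$ of the seed. An avalanche is connected by steps of length at most $\rho$. If it were seeded outside $\Xi^+$ and met $\Xi$, it would move a site outside $\Xi$ within $\rho$ of $\Xi$, and such a site is of none of the three kinds. So in that case $\mathcal E_z$ can fail only through a seed in $\Xi^+$ at time $\tau$.

The first phase adds no load on $\Xi^+$. The probability of such a seed is therefore at most
\[
 \kappa_+\E\ip{\1_{\Xi^+}}{Qp_\tau}\le\kappa_+\ip{\1_{\Xi^+}}{Qh'(\cdot-z)} .
\]
Sum over $z$. The neighborhood of $U_{\mathcal I_0}$ has at most $n^6$ sites and contributes at most $\kappa_+n^{13}$. The neighborhood of $B(3R')^c$ contributes a tiny amount. This proves \eqref{eq:Ez} and completes the induction.
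\end{proof}

\section{Branching structure and the avalanche law}\label{sec:law}

We restore the level index where needed, and $J$ again denotes the full kernel. Let $\nu_k$ and $\psi_k$ be the avalanche measure and Laplace exponent of level $k$ on $\Z^d$. For $m>0$ we regard the full system as level $\infty$, with $\eps_\infty=m^2$.

\subsection{Avalanche measures}

The following lemma expresses the Laplace exponent through small finite loads and allows us to pass to limits.

\begin{lemma}\label{lem:measure}
For $k\le\infty$ and finitely supported $a\ge0$, the process $t\mapsto S(ta)$ is pure jump with jump intensity $|a|_1\nu_k$. We have $\psi_k\le\kappa_+$, $\int s\,\nu_k(\mathrm ds)=1/\eps_k$, and
\begin{equation}\label{eq:small-load}
 \big|\E[1-e^{-\lambda S(a)}]-|a|_1\psi_k(\lambda)\big|\le\kappa_+^2|a|_1^2 .
\end{equation}
For $k<\infty$, $\psi_k(\lambda)$ is continuous in $m\in[0,1/2]$. For $m>0$, $\psi_k(\lambda)$ and the variance of $u_0(0)$ converge to their level-$\infty$ values as $k\to\infty$.
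\end{lemma}

\begin{proof}
Let $H\le\tilde H$ be matrices on $\Z^d$, both bounded by a fixed one of our kernels with positive dissipation. For bounded deterministic $f$, Lemma~\ref{lem:least}(iii) shows that $\sup_x|u_{\tilde H}(f)_x|/\log(2+|x|)$ is tight. When it is at most $t$, Lemma~\ref{lem:least}(i) places both $u_H(f)$ and $u_{\tilde H}(f)$ between $u_H(f\pm e)$, where $e:=t(\tilde H-H)\log(2+|\cdot|)$. The mean distance of these bounds is $2G_He$. It tends to zero at each site when $\tilde H-H\to0$ entrywise.

Equilibria therefore converge in probability at each site under changes of $m$, as $k\to\infty$, and as finite domains increase to $\Z^d$. Their moments converge by Lemma~\ref{lem:least}(iii). The means $\E S(a)=|Ga|_1$ converge too, so Scheff\'e's lemma gives convergence of $S(a)$ in $L^1$.

In a finite domain $\Lambda$, the number of seeds produced by the load $a$ is dominated by a Poisson variable with mean $\kappa_+|a|_1$. So $1-e^{-\lambda S(a)}$ differs in mean by at most $\kappa_+^2|a|_1^2$ from the sum of $1-e^{-\lambda|\av|_1}$ over avalanches. By stationarity, that sum has mean $\sum_xa_x\psi_x^\Lambda$, where
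$\psi^\Lambda_x:=\E\cN^x_\sigma(1-e^{-\lambda|\av|_1})\le\kappa_+$.
Taking $a=t\1_x$ shows that $\psi_x^\Lambda$ has a limit as $\Lambda\uparrow\Z^d$, which does not depend on $x$. Inequality \eqref{eq:small-load} holds with this limit in place of $\psi_k(\lambda)$.

Now sum $1-e^{-\lambda(\cdot)}$ over the increments of $t\mapsto S(ta)$ on finer and finer partitions of $[0,1]$. The sums are bounded by $\lambda S(a)$. They converge to the corresponding sum over jumps, plus $\lambda$ times the continuous part. Their means stay bounded as $\lambda\to\infty$, so the continuous part vanishes. This identifies the limit as $\psi_k(\lambda)$ and gives the jump intensity and its first moment. The continuity statements follow from \eqref{eq:small-load}.
\end{proof}

\subsection{The busy-period equation}

We can now make \eqref{eq:busy} precise. Let $\varsigma_k^2$ be the variance of $u_0(0)$ at level $k$ on $\Z^d$.

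\begin{proposition}\label{prop:busy}
Let $k<\infty$ and $\lambda\ge0$, and let $\phi\in[0,\kappa_+]$ solve $\phi=\psi_k(\lambda+\Delta\phi)$. Then, with $K=K_k$,
\[
 |\psi_{k+1}(\lambda)-\phi|\le K^{-60},\qquad
 \int s^3\,\nu_{k+1}(\mathrm ds)\le K^7,\qquad
 \varsigma_{k+1}\le\varsigma_k+K^{-1}.
\]
\end{proposition}

\begin{proof}
A solution $\phi$ exists by continuity. Put $\tilde\lambda:=\lambda+\Delta\phi$. Use the construction of Section~\ref{sec:step} with $v=0$ and $E=\mathcal I=\varnothing$. In the definition of a defective cube, add the tests $q=q_{y,b}\1_{\square_b}$ with
\[
 g_1(\av)=1\wedge\frac{|\av|_1}{2K},\qquad g_2(\av)=1-e^{-\tilde\lambda|\av|_1}.
\]
The bound \eqref{eq:Yb} is unaffected. For $g_1$ we have $2K\bar Z\le|q|_1/\eps$, by \eqref{eq:mean-response}. For $g_2$ we have $\bar Z=|q|_1\phi+O(1/n)$. To see this, apply \eqref{eq:small-load} and its finite-volume version to the load $q/n$. Outside a negligible event, the response to this load is at most $W$, vanishes off $B(b,3R)$, and is the same in $B_b$ as in $\Z^d$, by \eqref{eq:decay} and Lemma~\ref{lem:local}.

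Start from $F=0$, and let $a$ be a multiple of $Q\1_0$ with $|a|_1\le\Delta$. Since $a\le n^{-1/2}$, the barriers apply. We compute the response to $a$ by the second phase of the exploration, starting with the displacement $|a|_1/\Delta$ at the origin waiting to be passed on. We measure time by the total load added. As above, outside a negligible event this response vanishes off $B(3R')$ and its size is the level-$(k+1)$ variable $S:=S(a)$ on $\Z^d$.

Let $V_t$ be the sum of $|\av|_1\wedge2K$ over the avalanches up to time $t$ that are capped at the cube of their seed. Let $\tau$ be the first time at which one of the following happens:
\begin{enumerate}[label=(\alph*)]
\item the exploration ends;
\item $t=K^2$;
\item a cube meeting $B(4R')$ is not sound, or $D_t$ is nonzero off $B(3R')$, or $V_t\ne|D_t|_1$.
\end{enumerate}
For $t\le\tau$ we have $t\le|a|_1+\Delta V_t$, with equality at $\tau$ if (a) occurs and (c) does not. Split the load $Q(y-\cdot)/\Delta$ over the cubes. By \eqref{eq:Z}, \eqref{eq:transfer} and \eqref{eq:q}, up to time $\tau$,
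\begin{equation}\label{eq:rates}
\begin{aligned}
 &V_t\text{ has compensator at most }(1/\eps+K^{-170})\,t,\\
 &\textstyle\sum_{s\le t}\big(1-e^{-\tilde\lambda(V_s-V_{s-})}\big)
  \text{ has compensator }\Phi_t=(\phi+O(K^{-170}))\,t .
\end{aligned}
\end{equation}

By Doob's inequality and \eqref{eq:Yb}, a bad cube exists with probability at most $2n^{2A-\eta M/3}$. On $\Omega$, in the absence of bad cubes and intrusions, and when $D$ vanishes off $B(3R')$, every avalanche stays within $3R$ of its seed. Lemma~\ref{lem:exploration} and \eqref{eq:transfer} then show that (c) has probability at most $n^{-\eta M/4}$. Since $\Delta/\eps\le1-\eps'$ and $\eps'\ge K^{-1/8}$, inequality \eqref{eq:Bennett} with $\vartheta=\eps'/4$ shows that (b) has negligible probability. Hence, with probability at least $1-2n^{-\eta M/4}$,
\begin{equation}\label{eq:end}
 V_\tau=S,\qquad\tau=|a|_1+\Delta S\le K^2,\qquad S\le K^3 .
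\end{equation}

The process $\exp(-\tilde\lambda V_t+\Phi_t)$, stopped at $\tau$, is a martingale. It is bounded by a constant, because $t\le|a|_1+\Delta V_t$. On the event \eqref{eq:end}, its final exponent is $-\lambda S+\phi|a|_1+O(K^{-168})$. Therefore
\[
 \E e^{-\lambda S}=e^{-\phi|a|_1}+O(K^{-168}).
\]
Taking $|a|_1=K^{-84}$ and using \eqref{eq:small-load} proves the first assertion.

For the second, take $|a|_1=\Delta$. The response $D$ on $\Z^d$ satisfies $\E D_x^6\le(\E D_x)^{1/2}(\E D_x^{11})^{1/2}$. So \eqref{eq:decay} and Lemma~\ref{lem:least} give $\|S\|_6\le n^{3A}$. By \eqref{eq:end},
\[
 \Delta\int s^3\,\nu_{k+1}(\mathrm ds)\le\E S^3\le K^6\Delta/\eps'+2n^{9A-\eta M/8}\le K^7\Delta .
\]

For the third, Lemma~\ref{lem:barrier} gives $u(f_*^-)\le u'(0)\le u(f_*^+)$ in $\Lambda$ except with probability $n^{-\eta M/4}$. At the origin, the difference of the outer terms has mean at most $\delta$, by \eqref{eq:narrow}, and third moment at most $CW^3$. Its second moment is thus at most $C(\delta W^3)^{1/2}$. The sandwich holds on a part of $\Omega$ of positive probability, so $|(Gf_*^-)_0|\le K$. Lemma~\ref{lem:least}(iii) then controls the exceptional event, and we obtain
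$\|u_0'(0)-u_0(f_*^-)\|_2\le K^{-2}$.
By Lemmas~\ref{lem:least}(ii) and~\ref{lem:local}, the standard deviations of these two variables differ negligibly from $\varsigma_{k+1}$ and $\varsigma_k$.
\end{proof}

\subsection{The quadratic limit}

It remains to sum the errors over the scales. We do this in coordinates in which \eqref{eq:busy} acts as the identity.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (ii) follows from Proposition~\ref{prop:busy} and Lemma~\ref{lem:measure}, since $\varsigma_0<\infty$ and $\sum_kK_k^{-1}<\infty$.

For part (i), consider the curves
\[
 \Gamma_k:=\big\{\big(\psi_k(\lambda),\ \lambda-\eps_k\psi_k(\lambda)\big):\lambda\ge0\big\}.
\]
In the notation of Proposition~\ref{prop:busy}, the point of $\Gamma_k$ with parameter $\lambda+\Delta\phi$ is $(\phi,\lambda-\eps_{k+1}\phi)$. Thus every point of $\Gamma_{k+1}$ is within sup-distance $K_k^{-60}$ of $\Gamma_k$. Iterating and using Lemma~\ref{lem:measure}, we find that
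\begin{equation}\label{eq:curves}
 \text{every point of }\Gamma_j\text{ is within }2K_k^{-60}\text{ of }\Gamma_k,\qquad k\le j\le\infty .
\end{equation}

For $k\ge1$, the first three moments of $\nu_k$ are at most $\beta_k:=K_{k-1}^7$. For $k=0$ they are at most a constant $\beta_0\ge1$ depending only on $\mu$, because $\nu_0$ is the jump intensity of $T_0$. Set
\[
 \chi_k:=\frac{\eps_k^3}2\int s^2\,\nu_k(\mathrm ds).
\]
Let $(x,y)\in\Gamma_k$ have parameter $\lambda$, with $x\le1/(2\beta_k)$. Since $\psi_k$ is strictly increasing and $\psi_k(\lambda)\ge\lambda-\beta_k\lambda^2/2$, we have $\lambda\le2x$. Taylor's formula gives
$y=\chi_k\lambda^2/\eps_k^2+O(\beta_k\lambda^3)$. Substituting $\lambda=\eps_kx+y$ yields
\begin{equation}\label{eq:Taylor}
 y=\chi_kx^2+O(\beta_k^2x^3).
\end{equation}
By \eqref{eq:curves}, for $j\ge k$ and $(x,y)\in\Gamma_j$ with $K_k^{-21}\le x\le1/(4\beta_k)$,
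\begin{equation}\label{eq:ratio}
 y/x^2=\chi_k+O\big(\beta_k^2x+K_k^{-18}\big).
\end{equation}

The curve $\Gamma_{k+1}$ contains a point with $x=K_k^{-21}$. At that point, compare \eqref{eq:ratio} with \eqref{eq:Taylor} at level $k+1$. This gives $|\chi_{k+1}-\chi_k|\le CK_k^{-7}$. Each $\chi_k$ is continuous in $m\in[0,1/2]$, by Lemma~\ref{lem:measure} and the bound on third moments. So $\chi_k$ converges uniformly to a continuous function $\chi(m)=\chi_0+O(K_0^{-7})$. The number $\chi_0>0$ depends only on $\mu$. Hence $\chi(m)\ge\chi_0/2$ for large $\ell$, and we set $\chi:=\chi(0)$.

Finally, let $m>0$ and $(x,y)\in\Gamma_\infty$ with $K_k^{-21}\le x\le K_{k-1}^{-21}$ for some $k\ge1$. Then \eqref{eq:ratio} gives $y/x^2=\chi(m)+O(K_{k-1}^{-7})$. In other words,
\[
 \lambda=m^2\psi^{(m)}(\lambda)+\big(\chi(m)+o(1)\big)\psi^{(m)}(\lambda)^2
 \qquad\text{as }\psi^{(m)}(\lambda)\to0,
\]
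uniformly in $m$. This also shows that $\psi^{(m)}$ cannot reach a fixed small value $x$ before $\lambda=\chi_0x^2/4$. So $\psi^{(m)}(\lambda)\to0$ as $\lambda\to0$, uniformly in $m$, and \eqref{eq:quadratic} follows.
\end{proof}

\begin{remark}
For $\mu(\mathrm d\theta)=e^{-\theta}\dd\theta$, the measure $\nu_0$ is the standard exponential law. Thus $\chi_0=1$, and $\chi\to1$ as $\ell\to\infty$.
\end{remark}

\section{Conclusion}\label{sec:conclusion}

For a class of finite-dimensional interfaces among independent obstacles, the stationary avalanches follow the ABBM law and the heights have bounded variance. Branching is not built into the model. It appears one scale at a time, and the tilt symmetry fixes its mean exactly at each scale, so no parameter has to be tuned. All the microscopic dependence is absorbed into the single constant $\chi$.

Each hypothesis has an identifiable role. The condition $\alpha<4$ enters through \eqref{eq:ES}, where the correlation volume must be smaller than the square of the interaction volume. A large value of $d/\alpha$ makes powers of the inverse dissipation small compared with the interaction volume. A large $\ell$ starts the induction. The polynomial tail of $\cJ$ supplies a thinly spread feedback at every scale, and this is why strictly finite-range kernels are not covered.

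Nearest-neighbor elasticity and the full range $d>2(\alpha\wedge2)$ remain open. So do the spatial scaling limit of an avalanche, which is expected to be given by the Brownian force model \cite{LeDoussalWiese,LeDoussal}, and the law of its duration.

\begin{thebibliography}{99}

\bibitem{ABBM}
B.~Alessandro, C.~Beatrice, G.~Bertotti and A.~Montorsi.
Domain-wall dynamics and Barkhausen effect in metallic ferromagnetic materials. I. Theory.
\textit{J. Appl. Phys.} 68:2901--2907, 1990.

\bibitem{BodineauTeixeira}
T.~Bodineau and A.~Teixeira.
Interface motion in random media.
\textit{Comm. Math. Phys.} 334, 2015. arXiv:1311.5138.

\bibitem{Burkholder}
D.~L. Burkholder.
Distribution function inequalities for martingales.
\textit{Ann. Probab.} 1:19--42, 1973.

\bibitem{DDS}
N.~Dirr, P.~W. Dondl and M.~Scheutzow.
Pinning of interfaces in random media.
\textit{Interfaces Free Bound.} 13:411--421, 2011.

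\bibitem{DondlScheutzow}
P.~W. Dondl and M.~Scheutzow.
Positive speed of propagation in a semilinear parabolic interface model with unbounded random coefficients.
\textit{Netw. Heterog. Media} 7:137--150, 2012.

\bibitem{Feller}
W.~Feller.
\textit{An Introduction to Probability Theory and Its Applications}, Vol.~II, 2nd ed. Wiley, 1971.

\bibitem{Fisher}
D.~S. Fisher.
Collective transport in random media: from superconductors to earthquakes.
\textit{Phys. Rep.} 301:113--150, 1998.

\bibitem{FrohlichSpencer}
J.~Fr\"ohlich and T.~Spencer.
Absence of diffusion in the Anderson tight binding model for large disorder or low energy.
\textit{Comm. Math. Phys.} 88:151--184, 1983.

\bibitem{HaraSlade}
T.~Hara and G.~Slade.
Mean-field critical behaviour for percolation in high dimensions.
\textit{Comm. Math. Phys.} 128:333--391, 1990.

\bibitem{HutchcroftSandpile}
T.~Hutchcroft.
Universality of high-dimensional spanning forests and sandpiles.
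\textit{Probab. Theory Related Fields} 176:533--597, 2020.

\bibitem{HutchcroftLR}
T.~Hutchcroft.
Critical long-range percolation I: High effective dimension.
arXiv:2508.18807, 2025.

\bibitem{LeDoussal}
P.~Le Doussal.
Equivalence of mean-field avalanches and branching diffusions: from the Brownian force model to the super-Brownian motion.
arXiv:2203.10512, 2022.

\bibitem{LeDoussalWiese}
P.~Le Doussal and K.~J. Wiese.
Avalanche dynamics of elastic interfaces.
\textit{Phys. Rev. E} 88:022106, 2013. arXiv:1302.4316.

\bibitem{Middleton}
A.~A. Middleton.
Asymptotic uniqueness of the sliding state for charge-density waves.
\textit{Phys. Rev. Lett.} 68:670--673, 1992.

\bibitem{NarayanFisher}
O.~Narayan and D.~S. Fisher.
Threshold critical dynamics of driven interfaces in random media.
\textit{Phys. Rev. B} 48:7030--7042, 1993.

\bibitem{NarayanMiddleton}
O.~Narayan and A.~A. Middleton.
Avalanches and the renormalization group for pinned charge-density waves.
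\textit{Phys. Rev. B} 49:244--256, 1994.

\bibitem{NSTL}
T.~Nattermann, S.~Stepanow, L.-H. Tang and H.~Leschhorn.
Dynamics of interface depinning in a disordered medium.
\textit{J. Phys. II France} 2:1483--1488, 1992.

\bibitem{TLW}
T.~Thiery, P.~Le Doussal and K.~J. Wiese.
Spatial shape of avalanches in the Brownian force model.
arXiv:1504.05342, 2015.

\bibitem{WXZ}
Y.~Wang, W.~Xu and L.~Zhu.
A Hawkes microfoundation for multitype inverse Gaussian subordinators.
arXiv preprint, October 2026.

\bibitem{ZCDS}
S.~Zapperi, P.~Cizeau, G.~Durin and H.~E. Stanley.
Dynamics of a ferromagnetic domain wall: avalanches, depinning transition, and the Barkhausen effect.
\textit{Phys. Rev. B} 58:6353--6366, 1998.

\end{thebibliography}

\end{document}
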